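\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\GE}{\mathrm{GE}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\PP}{\mathbb P}
\newcommand{\zz}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\fc}{\mathfrak c}
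\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\sF}{\mathsf F}
\newcommand{\sI}{\mathsf I}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\car}{char}
\DeclareMathOperator{\wt}{wt}

\title[Stable transfer for symmetric varieties]{Stable transfer and the fundamental lemma for split symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the split irreducible symmetric varieties of rank at least two over a $p$-adic field that have no spherical roots of type $N$ and are not groups. For a variety in each isogeny class, we show that the stable orbital integrals are mirabolic orbital integrals on a general linear group, at parameters given by the root multiplicities. We prove the existence of smooth transfer, and the fundamental lemma for all spherical functions, in every residue characteristic. The generic stabilizers are non-abelian for most of these varieties, and three exceptional varieties are included.
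\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper compares the stable orbital integrals of a symmetric variety $X=G/H$ with orbital integrals on a general linear group. We show that two families of relative trace formulae, depending on complex parameters, account for all the varieties of Table~\ref{tab}. Up to isogeny and central tori, this table contains every split irreducible symmetric variety of semisimple rank at least two without spherical roots of type $N$, apart from the group varieties.

\subsection{Motivation}
Leslie \cite{Le1} has attached endoscopic varieties to a symmetric variety, with the aim of expressing its relative trace formula through stable ones. To extract information about periods, one must then compare the stable terms with a trace formula whose spectral side is understood. For unitary Friedberg--Jacquet periods, Leslie, Xiao and Zhang \cite{LXZ} use a trace formula on $\GL_{2n}$ containing a mirabolic Eisenstein series.

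In that example the generic stabilizer is a torus. This is unusual among the varieties allowed in \cite{Le1}. The generic stabilizer of $\SO_{4n}/\GL_{2n}$ is a form of $\SL_2^n$, and that of $E_7/\GE_6$ is a form of $\Spin_8$. We show that such a stabilizer can be exchanged for a mirabolic Eisenstein series evaluated at a non-central point.

\subsubsection{Prior work}
In rank one, Sakellaridis \cite{Sa} constructs transfer operators from the relative trace formulae of split affine homogeneous spherical varieties to a Kuznetsov formula. For the unitary Friedberg--Jacquet varieties, fundamental lemmas are proved in \cite{Le2,LXZ,HL}. Li and Liu \cite{LL} compare two Galois twists of the trace formula of $\GL_{2n}/\Sp_{2n}$, which have the same generic stabilizers. Mao and Wan \cite{MW} prove the fundamental lemma relating the Shalika model to the Kuznetsov formula of $\SO_{2n+1}$. In our comparisons the rank is arbitrary and the generic stabilizers on the two sides are different.

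Our theorem has an analogue in the theory of special functions. Spherical functions with arbitrary root multiplicities arise from vector-valued characters of $\GL_n$ in type $A$ \cite{EK}, and from vector-valued spherical functions on Grassmannians in type $BC$ \cite{Ob}.

\subsection{Orbital integrals}
Let $F$ be a finite extension of $\mathbb Q_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field of order $q$. All groups are split and carry their Chevalley models. We put $K=G(\cO)$, and write $\cS(\cdot)$ for locally constant compactly supported functions on $F$-points. The group $\GE_6$ is the similitude group of the norm of the split Albert algebra, and $E_6$ and $E_7$ are adjoint.

\begin{table}[htp]
\caption{The varieties and their parameters}\label{tab}
\begin{tabular}{|c|l|c|c|c|c|c|}\hline
&$X=G/H$&type&$n$&$k$&$a$&$b$\\ \hline
1&$\GL_{2n}/\Sp_{2n}$&$A$&$n$&2&&\\
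2&$\GE_6/F_4$&$A$&3&4&&\\ \hline
3&$\GL_{2n+r}/\GL_n\times\GL_{n+r}$&$BC$&$n$&1&$1+r$&1\\
4&$\Sp_{4n+2r}/\Sp_{2n}\times\Sp_{2n+2r}$&$BC$&$n$&2&$2+2r$&2\\
5&$\SO_{4n+2r}/\GL_{2n+r}\quad(r=0,1)$&$BC$&$n$&2&$1+2r$&1\\
6&$\SO_{2k+4}/\Gm\times\SO_{2k+2}$&$BC$&2&$k$&1&1\\
7&$E_6/\Gm\cdot\Spin_{10}$&$BC$&2&3&5&1\\
8&$E_7/\GE_6$&$BC$&3&4&1&1\\ \hline
\end{tabular}
\end{table}

In terms of the multiplicities of the restricted roots, $2k=m_{e_1-e_2}$, $2a=m_{e_1}+m_{2e_1}+1$ and $2b=m_{2e_1}+1$. Let $\fc$ be the space of monic polynomials of degree $n$. The invariants of $H$ give a map $\pi:X\to\fc$. For $f\in\cS(X)$ we consider the measure
\[
\mu(f)=\pi_*(f\,dx)
\]
on $\fc(F)$. Its density is the stable orbital integral of $f$ times the Weyl Jacobian.

We now describe the other side. In type $A$, let $X'=\GL_n$, with $t(x)=x$ and $\delta=1$. In type $BC$, let $X'=\GL_{2n}/\GL_n\times\GL_n$ be the variety of decompositions $F^{2n}=p_1\oplus p_2$, with base point $U_1\oplus U_2$. Let $t\in M_n$ be the compression to $U_1=F^n$ of the projection onto $p_1$ along $p_2$. For $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ put
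\[
\delta(g)=|\det C|^{a-1}|\det D|^{b-1}.
\]
In this case $\cS(X')$ denotes the space of smooth functions on $\GL_{2n}(F)$, with compact support in $X'(F)$, such that
\[
f'(g\diag(h_1,h_2))=|\det h_1|^{1-a}|\det h_2|^{1-b}f'(g).
\]
Thus $f'\delta$ is a function on $X'(F)$. In both types, let $f'_0$ be the spherical vector supported on $X'(\cO)$ with $f'_0(1)=1$.

Let $\sigma$ be the space of locally constant functions on $F^n\setminus\{0\}$ satisfying $\varphi(cv)=|c|^{-nk}\varphi(v)$. The group $\PGL_n(F)$ acts by $g\varphi(v)=|\det g|^{-k}\varphi(g^{-1}v)$. Put
\[
\Delta(t,v)=\det(v,tv,\dots,t^{n-1}v),\qquad
\wt_\varphi(t)=\int_{\PP^{n-1}(F)}|\Delta(t,v)|^{k-1}\varphi(v)\,dv,
\]
so that $\wt_{g\varphi}(gtg^{-1})=\wt_\varphi(t)$. We define a linear map from $\cS(X')\otimes\sigma$ to measures on $\fc(F)$ by
\[
\mu'(f'\otimes\varphi)=(\car t)_*\big(f'\,\delta\,\wt_\varphi(t)\,dx\big).
\]
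Up to an explicit factor, its density is the local orbital integral of the Jacquet--Zagier trace formula \cite{JZ} in type $A$, and that of \cite{LXZ} in type $BC$. The Eisenstein series is evaluated at $k$, and $a$ and $b$ determine the twisting characters.

\subsection{The main theorem}
We will find a parabolic subgroup $Q=LU$ of $G$, defined by a cocharacter of $H$, such that $L/(L\cap H)\simeq X'$. Integration over $U$-orbits gives a constant term map $\Lambda:\cS(X)\to\cS(X')$ with
\begin{equation}\label{eq:hecke}
\Lambda(\mathbf 1_{X(\cO)})=f'_0,\qquad \Lambda(h*f)=h^L*\Lambda f\quad(f\in\cS(X)^K).
\end{equation}
Here $h\mapsto h^L$ is the constant term homomorphism of spherical Hecke algebras, twisted by an unramified character. Let $\varphi_0\in\sigma$ be the spherical vector for which $\mu'(f_0'\otimes\varphi_0)$ has the same mass as $\mu(\mathbf 1_{X(\cO)})$.

\begin{Thm}\label{thm:main}
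Let $X$ be a variety of Table~\ref{tab}.
\begin{enumerate}
\item \emph{(Smooth transfer.)} For every $f\in\cS(X)$ there is $f'\in\cS(X')\otimes\sigma$ with $\mu(f)=\mu'(f')$. Unless $X=E_7/\GE_6$, one may take $f'=\Lambda(f^\natural)\otimes\varphi_0$, where $f^\natural$ is the average of $f$ over $H(\cO)$.
\item \emph{(Fundamental lemma.)} For every $f\in\cS(X)^K$ we have $\mu(f)=\mu'(\Lambda f\otimes\varphi_0)$. In particular, for every $h$ in the spherical Hecke algebra of $G$,
\[
\mu(h*\mathbf 1_{X(\cO)})=\mu'\big((h^L*f'_0)\otimes\varphi_0\big).
\]
\end{enumerate}
\end{Thm}

\begin{Rem}
An inner form of $(G,H)$ over a number field is split at almost all places, so part (2) is the fundamental lemma for all such forms. We do not treat outer forms, transfer at non-split places, transfer in the opposite direction, or the singular terms of the global trace formulae.
\end{Rem}

\subsection{Outline}
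Section~\ref{s:prelim} defines $\Lambda$. In Section~\ref{s:descent} we prove an integration formula, which applies when a generic point of $X$ and a generic point of an auxiliary flag variety together determine a conjugate of $Q\cap H$. Section~\ref{s:cases} finds such flag varieties in rows 1--7.

The variety $E_7/\GE_6$ needs other arguments. Section~\ref{s:fourier} shows that matching on the Albert algebra commutes with the Fourier transform. Section~\ref{s:transfer} deduces smooth transfer from an analysis of singular pencils. Section~\ref{s:fl} proves the fundamental lemma by passing through a Shalika model. Section~\ref{s:app} gives two applications.

\section{Preliminaries}\label{s:prelim}

\subsection{Constant terms}
Let $\lambda$ be a cocharacter of the split maximal torus of $H$. It defines parabolic subgroups $Q=LU\subset G$ and $Q_H=L_HU_H\subset H$, whose unipotent radicals have positive weights. Let $\bar\fu$ be the negative part of $\fh=\operatorname{Lie}H$.

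Suppose that $H$ acts on a smooth affine variety $X$, and let $X'$ be a component of the fixed locus of $\lambda$. Let $X^+\to X'$ be its attracting variety, and let $T^\pm X$ be the positive and negative parts of $TX|_{X'}$. The fibers of $X^+\to X'$ are affine spaces on which $\lambda$ acts linearly with positive weights. A volume form on an affine space is unique up to a scalar. Integration along the fibers therefore sends a function $f$ on $X(F)$ to a section $\Lambda f$ of $|\det T^+X|$.

When $X=G/H$ we take $X'=L/L_H$. Then $X^+=Q/Q_H$ is a closed subscheme of $X$ over $\cO$, and the fibers are $U$-orbits. The map $\Lambda$ is $L$-equivariant and $U$-invariant, and it preserves smoothness and compactness of support. By Lang's theorem and Hensel's lemma,
\begin{equation}\label{eq:lang}
Q(\cO)\text{ acts transitively on }X^+(\cO).
\end{equation}
Hence $\Lambda\mathbf 1_{X(\cO)}$ is a nonzero spherical vector supported on $X'(\cO)$. For $K$-invariant $f$, the Iwasawa decomposition gives
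\[
\Lambda(h*f)=\int_{L(F)}\int_{U(F)}h(lu)\,l\cdot\Lambda f\,du\,dl.
\]
These facts give \eqref{eq:hecke} once the sections of $|\det T^+X|$ are identified with $\cS(X')$.

\subsection{Coordinates}\label{ss:coord}
In rows 1 and 2, $X$ is the set of invertible elements of a Jordan algebra $J$ of degree $n$ and dimension $n+kn(n-1)$. We use additive Haar measures on $X\subset J$ and $X'\subset M_n$. In the other rows the measures are the invariant ones.

In rows 3 and 5--8, the group $H$ is a Levi subgroup and $\mathfrak g=V^-\oplus\fh\oplus V^+$. The variety $X$ is open in the product of two opposite flag varieties of $G$. The map $(x,y)\mapsto\exp(y)\exp(x)H$ is an $H$-equivariant open embedding of $V^+\times V^-$, which we call \emph{the chart}. The invariant measure is $dx\,dy$. On the chart of $X'$ we have $t=1+xy$ and $C=y$.

If moreover $a=1$, we say that $X$ is \emph{of tube type}. Then $V^+$ is a Jordan algebra $J$ as above, and exchanging the two points of the flag variety is a $G$-equivariant involution of $X$. In the constructions below it restricts to $(p_1,p_2)\mapsto(p_2,p_1)$ on $X'$, which acts by $-1$ on $\operatorname{Pic}X'=\zz$. Hence $\det T^\pm X$ is trivial. The units on $X'$ are constant, so the trivialization is unique up to a scalar.

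In each case $X'$ will contain a maximal flat of $X$, with the same little Weyl group. The Chevalley isomorphism (see \cite{Ri}, and \cite{Le1} for general $H$) gives $X/\!\!/H=X'/\!\!/L_H$. We let $\pi$ be the invariant map that extends $\car t$.

\section{Descent along a flag variety}\label{s:descent}

Let $X$ be a smooth irreducible affine $H$-variety with an invariant volume form, and let $X'$ be as above. Let $\cB$ be a flag variety of $H$, let $Z$ be a component of $\cB^\lambda$, and let $Z^+$ be its attracting variety. For $(x,z)\in X'\times Z$ the action gives a linear map
\[
j(x,z):\bar\fu\longrightarrow T_x^-X\oplus T_z^-\cB.
\]

\begin{Def}
The pair $(\cB,Z)$ is \emph{compatible} with $X'$ if
\begin{enumerate}
\item[(a)] the source and target of $j$ have the same dimension, and
\item[(b)] there is a $Q_H$-stable open subset $\Omega\subset X^+\times Z^+$, meeting $X'\times Z$, such that any $h\in H(\bar F)$ with $h\Omega\cap\Omega\neq\emptyset$ lies in $Q_H$.
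\end{enumerate}
\end{Def}

To check (b), it is enough to recover $Q_H$ from a point of $\Omega$ by an $H$-equivariant rule.

\begin{Prop}\label{prop:descent}
Suppose that $(\cB,Z)$ is compatible. There is a positive $L_H(\cO)$-invariant section $\varphi$ of $|\det T^-\cB|^{-1}\otimes|\det TZ|^{-1}$ such that
\[
\int_{X(F)}f=\int_{X'(F)\times Z(F)}\Lambda f(x)\,|\det j(x,z)|\,\varphi(z)
\]
for every integrable $H(\cO)$-invariant function $f$. Here the volume form of $X$ makes the integrand a density.
\end{Prop}

\begin{proof}
Consider the action map $m:H\times^{Q_H}(X^+\times Z^+)\to X\times\cB$. Its source and target have the same dimension by (a), and it is injective on a dense open set by (b). Hence it is birational. The stabilizer of a point of $\Omega\cap(X'\times Z)$ lies in $Q_H$, so $j$ is injective there and $\det j\not\equiv0$.

Give $\cB(F)$ its $H(\cO)$-invariant probability measure $d\beta$, and pull $f\,dx\,d\beta$ back by $m$. The group $H(\cO)$ is transitive on $(H/Q_H)(F)$. So $\int f$ is a constant times the integral of $f$ over $(X^+\times Z^+)(F)$ against the Jacobian of $m$. This Jacobian is the determinant of the map from $\bar\fu$ to the normal bundle of $X^+\times Z^+$.

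Restrict it to the fiber over a point $(x,z)$ with $\det j(x,z)\ne0$. The fiber is an affine space, so the determinant of the normal bundle has a trivialization which is unique up to a scalar, and hence $\lambda$-homogeneous. The Jacobian becomes a $\lambda$-homogeneous polynomial whose value at the origin is $\det j(x,z)\neq0$. As all weights are positive, it is constant.

Integration over the fibers of $X^+\to X'$ now produces $\Lambda f$. Integration of $d\beta$ over the fibers of $Z^+\to Z$ produces a positive $L_H(\cO)$-invariant section $\varphi$. It is finite, because $L_H(\cO)$ is transitive on $Z(F)$ and the formula holds for all $f\geq0$.
\end{proof}

The treatment of the Jacobian is the one used for Levi-movable intersections in \cite{BK}.

\section{Transfer by the constant term}\label{s:cases}

We prove Theorem~\ref{thm:main} in rows 1--7. Suppose that we have a compatible pair with $Z=\PP^{n-1}$ and
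\begin{equation}\label{eq:jac}
\det j(x,[v])=s(x)\,\Delta(t,v)^{k-1},
\end{equation}
where $s$ is a section of $\det T^-X$. We require $s$ to be constant in type $A$, and to have the divisor of $(\det C)^{a-1}(\det D)^{b-1}$ in type $BC$. The equation $|s|\,\Lambda f=\delta f'$ then identifies $\Lambda f$ with an element $f'\in\cS(X')$. This identification is $L$-equivariant up to a positive character, and we scale it so that \eqref{eq:hecke} holds.

The section $\varphi$ of Proposition~\ref{prop:descent} is a multiple of $\varphi_0$. Applying the proposition to $f^\natural\cdot(\xi\circ\pi)$ for $\xi\in\cS(\fc)$ gives $\mu(f)=c\,\mu'(\Lambda f^\natural\otimes\varphi_0)$, and the choice $f=\mathbf 1_{X(\cO)}$ shows that $c=1$. This proves both parts of the theorem. The identity holds for all integrable $f$.

\begin{Lem}\label{lem:degree}
Let $X$ be of type $A$ or of tube type. Suppose that $(\cB,\PP^{n-1})$ is compatible and that $\det T^-\cB$ has degree $n(k-1)$. Then \eqref{eq:jac} holds.
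\end{Lem}

\begin{proof}
The negative part of $J$ has dimension $e=(k-1)n(n-1)/2$. In type $A$, $\det j$ is therefore an $\SL_n$-invariant polynomial on $M_n\times F^n$ of bidegree $(e,n(k-1))$. The same is true of $\Delta^{k-1}$. The set $\{\Delta\ne0\}$ is a $\GL_n$-torsor over $\fc$. So $\det j/\Delta^{k-1}$ is a homogeneous polynomial of degree zero on $\fc$, that is, a constant.

In tube type the same argument applies on the chart, with the group $\GL_n\times\GL_n$ and degree $e$ in each of $x$ and $y$. The ratio is a rational function of $\car(xy)$. It is a polynomial because the set where $\Delta\cdot\det x\neq0$ is a torsor over $\fc$. Finally, the global trivialization of $\det T^-X$ agrees with the coordinate one up to a constant, since the chart is an affine space.
\end{proof}

\subsection{Three classical families}
In the following cases $Z^+=Z$, and Lemma~\ref{lem:degree} applies.

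\emph{Row 1.} Here $J$ is the space of self-adjoint endomorphisms of a symplectic space $V=E\oplus E^*$. Let $\lambda$ have weights $1$ and $-1$ on $E$ and $E^*$, and take $\cB=\PP(V)$ and $Z=\PP(E)$. Then $T^-\cB=E^*\otimes\cO(1)$, and (a) reads $\binom{n+1}2=\binom n2+n$. An element $x\in X^+$ preserves $E$, and generically $E$ is the span of the vectors $x^iv$. This gives (b).

\emph{Row 5 with $r=0$.} Here $H=\GL(V)$ and $V^+=\wedge^2V$. Let $\lambda$ have weights $1$ and $-1$ on two complementary $n$-dimensional subspaces $E$ and $E'$. Take $\cB=\PP(V)$ and $Z=\PP(E)$. Then $T^-\cB=E'\otimes\cO(1)$, and (a) reads $n^2=2\binom n2+n$. Generically $E$ is the span of the vectors $(xy)^iv$.

\emph{Row 6.} Here $V^\pm$ are copies of a quadratic space $E\oplus M_2\oplus E^*$ with $\dim E=k-1$. Let $\lambda$ have weights $1,0,-1$ on the summands. Let $Z=\PP^1$ consist of the maximal isotropic subspaces $\ell=E\oplus\Hom(F^2,Fv)$, and let $\cB$ be the component of the isotropic Grassmannian containing it. Then $T^-\cB=\wedge^2E^*\oplus E^*\otimes\cO(1)^{2}$ has degree $2(k-1)$, and both sides of (a) equal $\binom{k-1}2+4(k-1)$. For generic $x,y\in E^\perp$ we have $E=\ell\cap x^\perp\cap y^\perp$.

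\subsection{The Albert algebra}\label{ss:albert}
In row 2, $J$ is the split Albert algebra. The first Tits construction gives three-dimensional spaces $E$ and $E'$ with
\[
\fh=\mathfrak{sl}(E)\oplus\mathfrak{sl}(E')\oplus(\Sym^2E\otimes E')\oplus(\Sym^2E\otimes E')^*.
\]
The algebra $J$ is the sum of $J'=\operatorname{End}E=M_3$ and of three copies each of $E'$ and $E'^*$. Let $\lambda$ be the cocharacter of $\SL(E')$ with weights $(2,-1,-1)$. Then $J=J^-\oplus J'\oplus J^+$ with $\dim J^\pm=9$. The weight spaces $\fh_1,\fh_2,\fh_3$ have dimensions $12,6,2$, and $\fh_2=\Sym^2E$.

Let $\cB\subset\PP(\fh)$ be the variety of long root lines. It has dimension $15$ and anticanonical bundle $\cO(8)$. Take $Z=\{[v^2]:v\in E\}\simeq\PP^2$. On $Z$ we have $T^+\cB=\fh_3\otimes\cO(2)$. Hence $T^-\cB$ has rank $11$ and degree $16-3-4=9$, and (a) reads $20=9+11$.

Let $\Omega$ consist of the pairs $(x,[e])$ whose limit $(x',[v^2])$ has $\car x'$ separable and $\Delta(x',v)\ne0$. We recover $Q_H$ by instability theory, using the Killing norm on cocharacters. By Kempf \cite{Ke}, the optimal destabilizing cocharacters of an unstable vector define one parabolic subgroup, and they are conjugate under it up to scaling. By the Kirwan--Ness criterion \cite{Ne}, a destabilizing cocharacter is optimal if the lowest weight component of the vector is semistable for the subgroup of its centralizer orthogonal to it.

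The normal space to the orbit of $x'$ is $F[x']$, which has weight zero. So the $U_H$-orbit of $x'$ is open in $x'+J^+$. It is also closed, so we may assume $x=x'$. Over $\bar F$ we may further assume that $x$ is diagonal. Its stabilizer is then the long root subgroup $M=\Spin_8$, which contains the image of $\lambda$.

The subgroup of $Z_M(\lambda)$ orthogonal to $\lambda$ is generated by the diagonal torus of $\SL(E)$ and a subgroup $\SL_2\subset\SL(E')$ that acts trivially on $\fh_2$. The lowest component $v^2$ of $e$ is semistable for it, because $\Delta(x,v)\neq0$ means $v_1v_2v_3\ne0$. So $\lambda$ is optimal for $e$ in $M$. It follows that $Q_H$ is the parabolic subgroup of $H$ defined by any cocharacter of the stabilizer of $x$ that is optimal for $e$. This proves (b), and Lemma~\ref{lem:degree} applies.

\subsection{The symplectic family}
In row 4, $X$ is the variety of nondegenerate $2n$-planes in $V_1\oplus V_2$. Write $V_1=U_1\oplus U_1^*$ and $V_2=U_2\oplus V_0\oplus U_2^*$ with $\dim V_0=2r$. Let $\lambda$ have weight $1$ on $U_i$, weight $0$ on $V_0$ and weight $-1$ on $U_i^*$. Then $X'$ consists of the planes $p_1\oplus\operatorname{Ann}(p_2)$ with $U_1\oplus U_2=p_1\oplus p_2$, and
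\begin{align*}
T^-X&=\Hom(p_1,V_0)\oplus(p_1^*\otimes p_2^*),\\
\bar\fu&=\Hom(U_2,V_0)\oplus\Sym^2U_1^*\oplus\Sym^2U_2^*.
\end{align*}
Take $\cB=\PP(V_1)$ and $Z=\PP(U_1)$, so that (a) holds. Let $\epsilon$ be the orthogonal projection onto a plane in $X^+$. Generically, $U_1$ is the cyclic span of $v$ under $\mathrm{pr}_{V_1}\epsilon$, and $U_2=\mathrm{pr}_{V_2}\epsilon\,U_1$. This gives (b).

The weight $-1$ part of $j$ has determinant $(\det C)^{2r}$. The weight $-2$ part is
\[
(S_1,S_2)\longmapsto({}^tAS_1B+{}^tCS_2D,\ S_1v).
\]
Multiply the first entry by ${}^tC^{-1}$ on the left and by $D^{-1}$ on the right, and eliminate $S_2$ by taking alternating parts. Then apply the congruence by $CA^{-1}$. The determinant becomes $(\det C\det D)^n(\det A/\det C)^{n-1}$ times that of
\[
S_1\longmapsto(S_1\beta-{}^t\beta S_1,\ S_1v),\qquad \beta=BD^{-1}CA^{-1}=1-t^{-1}.
\]
This last map is the map $j$ of row 1. Its determinant is a constant times $\Delta(\beta,v)=\pm(\det t)^{1-n}\Delta(t,v)$. Since $\det t=\det A\det D/\det g$, for $\det g=1$ we obtain
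\[
\det j=\mathrm{const}\cdot(\det C)^{2r+1}\det D\cdot\Delta(t,v),
\]
which is \eqref{eq:jac}.

\subsection{Reduction to tube type}\label{ss:nontube}
There is nothing to prove in row 3 with $r=0$. There remain row 3 with $r>0$, row 5 with $r=1$, and row 7. Here we descend in two steps.

The space $V^-$ consists of $(n+r)\times n$ matrices, of alternating forms of size $2n+1$, or of half-spinors of $\Spin_{10}$. Accordingly, let $J\subset V^-$ consist of $n\times n$ matrices, of alternating forms of size $2n$, or of half-spinors of $\Spin_8$. Let $\lambda_0$ be a cocharacter of $H$ that is trivial on $J$ and has a single negative weight on $V^-/J$. Its fixed component $X_1$ is the variety of tube type with the same $n$ and $k$.

Take $\cB$ to be a point. On the chart, $X^+$ is given by $y\in J$. Generically, $Q_H$ is the stabilizer of the image of $y$, of its kernel, or of the line spanned by its square in the vector representation. The map $j:\bar\fu\to V^-/J$ is multiplication by $y$ between spaces of dimension $n(a-1)$. Its determinant is a constant times $N(y)^{a-1}$, where $N$ is the norm of $J$.

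This determinant has no further zeros outside the chart. Indeed, $T^-X$ is the pullback of the normal bundle of the flag variety with big cell $J$ inside the one with big cell $V^-$. The degree of this bundle is the difference of the Fano indices, which is $r$, $2$ or $4$. In each case this is $a-1$, and $N$ is a section of degree one.

Proposition~\ref{prop:descent} thus expresses $\mu(f)$ as the image of the measure $|N|^{a-1}\Lambda_0f^\natural$ on $X_1$. We apply the result for $X_1$ to this measure. The section $N(y)$ is constant along the fibers of the second descent, and it restricts to $\det C$ on $X'$. This proves the theorem, with $\Lambda$ the composite of the two constant terms. The corresponding cocharacter is $m\lambda_0+\lambda_1$ for $m\gg0$, where $\lambda_1$ is the cocharacter used for $X_1$.

\section{The Fourier transform on the Albert algebra}\label{s:fourier}

In Sections \ref{s:fourier}--\ref{s:fl} we have $n=3$, $k=4$, $G=E_7$ and $H=\GE_6$. We keep $J$, $J'$ and $\lambda$ from Section~\ref{ss:albert}, and put $R=\operatorname{Aut}J=F_4$. The Levi subgroup $L$ has type $A_5\times A_1$, and it acts on $X'$ through $\PGL_6$ with kernel $\GL_2\subset R$.

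Let $N$ be the norm of $J$, let $\la\cdot,\cdot\ra$ be the trace form, and let $h\mapsto h^*$ be the adjoint. Define $\nu$ by $N(hx)=\nu(h)N(x)$, so that $\det h=\nu(h)^9$. Put $Y=\{N\ne0\}$. By Gaussian elimination, every $H(\cO)$-orbit in $J(F)$ contains a diagonal matrix whose entries are zero or powers of $\varpi$. In particular, we may fix a continuous map $z\mapsto h_z$ from $Y(F)$ to $H(F)$ with $h_z1=z$.

Fourier transforms are taken with a character $\psi$ of conductor $\cO$. We write $\mu_J$, $\mu_J'$ and $\Lambda_J$ for the maps of row 2. We say that $\Phi\in\cS(J)$ and $\Phi'\in\cS(J')\otimes\sigma$ \emph{match} if $\mu_J(\Phi)=\mu'_J(\Phi')$. Until the end of Section~\ref{s:fl} we normalize $\varphi_0$ as in row 2, so that $\Phi$ matches $\Lambda_J\Phi^\natural\otimes\varphi_0$.

\begin{Lem}\label{lem:density}
The kernel of $\mu'_J$ is spanned by the elements $g\Phi'-\Phi'$ with $g\in\GL_3(F)$.
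\end{Lem}

\begin{proof}
The coinvariants form a sheaf on $\fc(F)$, whose stalk at $P$ is the space of coinvariants of $\cS(\car^{-1}P)\otimes\sigma$ \cite{BZ}. This stalk surjects onto the space of germs at $P$ of the measures $\mu'_J(\Phi')$. Let $m$ be the largest multiplicity of a root of $P$. It suffices to show that the stalk has dimension at most $m$, and that there are $m$ independent germs.

The dimension of the stalk is at most the number of orbits $\mathbb O\ni(x,[v])$ in $\car^{-1}P\times\PP^2$ such that $|\det T\PP^2|^4=|\det T\mathbb O|$ on the stabilizer. Suppose that $F^3=V_1\oplus V_2$ is $x$-stable, with $v\in V_1$ and $\dim V_2=l>0$. The scalar $c$ on $V_2$ acts on $T\PP^2$ with determinant $c^l$. Now $T\mathbb O$ is an extension of the tangent space to the conjugacy class of $x$, which is symplectic, by a subspace of $T\PP^2$. So $c$ acts on $T\mathbb O$ with determinant $c^{l'}$, where $l'\le l<4l$. Such an orbit does not contribute.

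In dimension three, such a decomposition exists whenever $x$ is not regular. If $x$ is regular, then $F^3=F[\tau]/P$, and $v$ must be nonzero in every primary component. This leaves $m$ orbits.

Next let $x(P)$ be a local analytic section of $\car$ through regular matrices, and let $\phi\in\cS(F^3)$. The continuous function $\int|\Delta(x(P),v)|^3\phi(v)\,dv$ is the density of a germ, as one sees by taking $\Phi'$ supported near the section. This settles the case $m=1$.

If $m=3$, we may work near $\tau^3$ and let $x(P)$ be multiplication by $\tau$ on $F[\tau]/P$. Evaluate at $P=\tau^3-\varpi^{3i+1}$ and put $\varepsilon=q^{-i-1/3}$. Then
\[
|\Delta|^3=\max(|v_0|,\varepsilon|v_1|,\varepsilon^2|v_2|)^9.
\]
For $l=0,1,2$, let $\phi$ be the characteristic function of $\{v\in\cO^3:|v_l|=1\}$. Insert the terms of the maximum one at a time and rescale the variables. The three densities then take the form
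\[
c_0,\qquad *+c_1\varepsilon^{10},\qquad *+*\,\varepsilon^{10}+c_2\varepsilon^{21},
\]
with constant coefficients and $c_l>0$. They are independent.

If $m=2$, the same computation at $(\tau^2-\varpi^{2i+1})(\tau-\tau_0)$ gives $c_0$ and $*+c_1q^{-7i}$.
\end{proof}

\begin{Prop}\label{prop:fourier}
Two functions match if and only if their Fourier transforms match.
\end{Prop}

\begin{proof}
Since $(J^+)^\perp=J'\oplus J^+$, the map $\Phi\mapsto\Lambda_J\Phi^\natural$ commutes with the Fourier transform. The kernel of $\mu'_J$ is stable under the Fourier transform by Lemma~\ref{lem:density}.
\end{proof}

\section{Smooth transfer for $E_7$}\label{s:transfer}

\subsection{Singular pencils}
Let $\Sigma\subset J\times J$ be the set of pairs $(x,z)$ such that $N$ vanishes on the span of $x$ and $z$. Let $H(F)$ act on functions by
\[
(h\star\Psi)(x,z)=|\nu(h)|^{-9}\Psi(h^{-1}x,h^{-1}z).
\]

\begin{Lem}\label{lem:pencil}
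The coinvariants of $\cS(\Sigma)$ for this action vanish.
\end{Lem}

\begin{proof}
By \cite[Theorem 6.9]{BZ}, it suffices to show that no orbit $\mathbb O\subset\Sigma$ carries an invariant functional. Such a functional requires $|\det T\mathbb O|=|\nu|^9$ on the stabilizer. The character $\nu^{-9}\det T\mathbb O$ is defined over $F$, so it is enough to show that it is nontrivial on the identity component of the stabilizer. We may therefore work over $\bar F$, and change the basis of the pencil by $\GL_2$. Note that $H$ acts on $J\times J$ with determinant $\nu^{18}$.

Under $\Spin_{10}$ we have $J=V\oplus S\oplus\bar F$, with summands of dimensions $10,16,1$. The norm is $N(v,s,c)=c\,\mathrm q(v)-\la v,s^2\ra$, where $s\mapsto s^2\in V$ is the quadratic covariant. Let $\omega$ be the cocharacter with weights $0,1,2$ on the summands. Then $\nu$ has weight $2$, and the positive part of $\fh$ has weight $1$ and dimension $16$.

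\emph{Case 1: $x,z\in V$.} Then $\omega$ fixes the pair, and $\det T\mathbb O$ has weight at most $16<18$. This covers the pencils whose members all have rank at most one, since $H$ is transitive on the points and on the lines of the Cayley plane.

In the remaining cases we may assume that $x\in V$ and $\mathrm q(x)\ne0$. The orbit of $x$ is a hypersurface with normal line $\bar F$. The pair lies in $\Sigma$ exactly when $z=(z_V,s,0)$ and $s^2$ is orthogonal to $x$ and $z_V$. We may assume $s\neq0$. The stabilizer of $x$ contains $\Spin_9$, the image of $\omega$, and a unipotent group that translates $z_V$ by the image $s\cdot S$ of the polarized covariant. By Igusa \cite{Ig}, $\Spin_9$ has two orbits of nonzero spinors with $\la x,s^2\ra=0$. One has $s^2\neq0$ and dimension $15$. The other consists of the pure spinors and has dimension $11$.

\emph{Case 2: $s^2\ne0$.} Then $s\cdot S=(s^2)^\perp$, so we may assume $z_V=0$, and $\mathbb O$ has codimension at most $1+(27-15-9)=4$. The map from pairs to binary cubic forms is a submersion at $(x,z)$, as one sees by varying $x$ and $z$ in $V\oplus\bar F$. Hence the normal space is the space of binary cubics, and $\det T\mathbb O=\nu^{14}$. The $\Spin_9$-orbit of $s$ is a cone, so the stabilizer of $s$ in $\Spin_9\times\omega(\Gm)$ surjects onto $\Gm$. Thus $\nu$ is nontrivial on its identity component.

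\emph{Case 3: $s$ is pure.} Then $\ell=s\cdot S$ is a maximal isotropic subspace. After a translation of $z_V$, we may choose a hyperbolic basis with $\ell=\la e_1,\dots,e_5\ra$, $x\in\la e_1,e_1^*\ra$ and $z_V\in\la e_1^*,e_2^*\ra$. The cocharacter of $\Spin_{10}$ with weights $-2,2$ on $e_3,e_3^*$, and $0$ on the other basis vectors, has weight $-1$ on $s$. Its product with $\omega$ fixes $(x,z)$, and $\nu$ has weight $2$ for this product.

The normal space to $\mathbb O$ has a filtration with the following quotients. There are two copies of $\bar F$, of total weight $4$. There is the normal space to the cone of pure spinors, with weights $2,2,0,2,2$. Finally there is a quotient of $V/\ell$, whose weights are $0,0,2,0,0$. So $\det T\mathbb O$ has weight $36-12$ or $36-14$, and neither is $18$.
\end{proof}

\subsection{Transfer on the chart}
\begin{Prop}\label{prop:chart}
Theorem~\ref{thm:main}(1) holds for functions supported in the chart $J\times J$ of $X$.
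\end{Prop}

\begin{proof}
Let $\Phi(x,y)$ be such a function, where $H$ acts on $y$ by $h^{*-1}$. Let $\tilde\Phi(x,z)$ be its Fourier transform in $y$. The measure $\mu(\Phi)$ depends only on the image of $\Phi$ in the $H(F)$-coinvariants, and $H(F)$ acts on $\tilde\Phi$ by $\star$. By Lemma~\ref{lem:pencil} we may assume that $\tilde\Phi$ vanishes on $\Sigma$.

The function $\Delta(x,z,v)=(\det x)^2\Delta(zx^{-1},v)$ on $J'\times J'\times F^3$ is semi-invariant under $\GL_2$. This follows from $\Delta(t+c,v)=\Delta(t,v)$ and $\Delta(t^{-1},v)=\pm(\det t)^{-2}\Delta(t,v)$. We claim that there is $\tilde\Phi'\in\cS(J'\times J')\otimes\sigma$ such that
\begin{equation}\label{eq:pencil}
\tilde\Phi\,dx\,dz\quad\text{and}\quad\Big(\int_{\PP^2(F)}|\Delta(x,z,v)|^3\,\tilde\Phi'(x,z)(v)\,dv\Big)dx\,dz
\end{equation}
have the same image on the space of binary cubics. Using $\GL_2(F)$ and a partition of unity, we may assume that $Nx\ne0$ on the support of $\tilde\Phi$. In the coordinates $(x,h_x^{-1}z)$, the first image is a finite sum of products $\alpha\otimes\mu_J(\Psi)$ on $F^\times\times\fc(F)$, with $\alpha$ smooth and compactly supported. The coordinates $(x,zx^{-1})$ show that every product $\alpha\otimes\mu'_J(\Psi')$ occurs as a second image. The claim follows from row 2.

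Let $\Phi'$ be the function with partial Fourier transform $\tilde\Phi'$. Up to the shift $t\mapsto t-1$, the contributions of $\val Nx=m$ to $\mu(\Phi)$ and $\mu'(\Phi')$ are $\mu_J(\Phi_m)$ and $\mu'_J(\Phi'_m)$, where
\begin{align*}
\Phi_m(u)&=\int_{\val Nx=m}\Phi(x,h_x^{*-1}u)\,|Nx|^{-9}dx,\\
\Phi'_m(u)&=\int_{\val \det x=m}\Phi'(x,x^{-1}u)\,|\det x|^{-3}dx.
\end{align*}
These are Schwartz functions. Their Fourier transforms at $\xi$ are the integrals of $\tilde\Phi(x,h_x\xi)$ and $\tilde\Phi'(x,\xi x)$ over the same sets. The measures attached to the Fourier transforms are obtained from the two measures \eqref{eq:pencil} in the same way: restrict to $\val Nx=m$, multiply by $q^{9m}$, and push forward by $N(\tau x-z)/Nx$. So they are equal. By Proposition~\ref{prop:fourier}, $\Phi_m$ matches $\Phi'_m$. Summing over $m$ gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(1) for $E_7$}
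The statement is local on $\fc(F)$. The preimage of $\{P(0)\ne0\}$ lies in the chart. Exchanging the two points replaces $t$ by $1-t$, so Proposition~\ref{prop:chart} also covers $\{P(1)\ne0\}$. If $P(0)=P(1)=0$, then $P$ has a simple root in $F$, and we use semisimple descent.

Let $\beta_1,\beta_2,\beta_3$ be the strongly orthogonal roots of $G$ given by the diagonal entries of $J$. Let $H_1$ be the centralizer of $\beta_3^\vee$ in $H$. It acts on the subvariety $X_2\times X_1\subset X$, where $X_2$ is the variety of row 6 with $k=4$ and $X_1=\PGL_2/\Gm$. Write $\circ$ for the locus where the quadratic and the linear polynomial are coprime.

At a point of the flat lying in this locus, the restricted roots $e_3\pm e_i$ are nontrivial, and the stabilizer in the little Weyl group fixes the index $3$. Hence the stabilizer in $H$ lies in $H_1$, and $H\times^{H_1}(X_2\times X_1)^\circ\to X$ is \'etale there. Luna's fundamental lemma \cite{Lu} shows that this map is the base change of the multiplication map $(\fc_2\times\fc_1)^\circ\to\fc$. As $H_1$ is a Levi subgroup, $H(F)$ is transitive on $(H/H_1)(F)$. So near $P$, the measure $\mu(f)$ is the image of a test measure on $(X_2\times X_1)^\circ$.

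By row 6, it is a finite sum of images of measures $f'\,\wt_{\varphi_2}(t_2)$ on $(X_2'\times X_1)^\circ$, with $f'$ a test measure. We have
\[
\Delta(t_2\oplus t_1,(v_2,v_1))=\pm\det(t_1-t_2)\,\Delta(t_2,v_2)\,v_1.
\]
Write $\varphi_2$ as the integral over scalars of some $\phi\in\cS(F^2)$, and let $\varphi\in\sigma$ be obtained in the same way from $\phi\otimes\mathbf 1_\cO$. Then $\wt_\varphi(t_2\oplus t_1)$ is a constant times $|\det(t_1-t_2)|^3\wt_{\varphi_2}(t_2)$. Divide $f'$ by this locally constant factor, and average over a compact open subgroup of $\GL_3\times\GL_3$ that fixes $\varphi$. The action map to $X'$ is a submersion, so the result is a test measure on $X'$. Together with $\varphi$, it has the required image. \qed

\section{The fundamental lemma for $E_7$}\label{s:fl}

We view $\mu(f)$ as a pairing of $\mathbf 1_{X(\cO)}$ with $f$, and unfold the first copy of $X$ to a Shalika model, in the sense of \cite{SV}. There row 2 gives the fundamental lemma for the basic vector. We then move from this vector to the unfolding of $\mathbf 1_{X(\cO)}$ by operators that preserve matching. The use of Fourier transforms to prove fundamental lemmas goes back to Jacquet \cite{Ja}, and operators acting by gamma factors are used for this purpose in \cite{MW}.

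\subsection{Operators on the Shalika model}
We regard $X$ as the set of transversal pairs in the flag variety with big cell $J$, with base point $(\infty,0)$. Let $n(x)$ be translation by $x\in J$. Let $w\in K\cap L(F)$ be the element acting by $u\mapsto-u^{-1}$. Put $H^1=\{h\in H(F):|\nu(h)|=1\}$, choose $\eta\in L_H(F)$ with $\val\nu(\eta)=1$, and set $d=9$.

We use the same letters for $\PGL_6$, with $J$ replaced by $J'$ and $d=3$. There $\diag(h_1,h_2)\in H$ acts by $x\mapsto h_1xh_2^{-1}$, and $R=\{h_1=h_2\}$. We also allow coefficients in $\rho$, which is either the trivial representation or $\sigma$. For $i=1,2$ put $\rho_i(\diag(h_1,h_2))=\rho(h_i)$. On $E_7$ we always take $\rho$ to be trivial.

Let $\cX_i$ and $\cW$ be the spaces of smooth $\rho$-valued functions on $G(F)$ with
\begin{align*}
\vartheta(gh)&=\rho_i(h)^{-1}\vartheta(g)&&(\vartheta\in\cX_i,\ h\in H^1),\\
W(grn(x))&=\psi(\tr x)\rho(r)^{-1}W(g)&&(W\in\cW,\ r\in R(F),\ x\in J(F)),
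\end{align*}
and with compact support modulo these subgroups. Define $G(F)$-equivariant operators
\begin{align*}
T\vartheta(g)&=\rho_i(\eta)\vartheta(g\eta),&\sF\vartheta(g)&=\int_J\vartheta(gn(x))\psi(-\tr x)\,dx,\\
w\vartheta(g)&=\vartheta(gw),&\sI W(g)&=\int_{H^1/R}\rho_i(h)W(gh)\,dh.
\end{align*}
Thus $\sF:\cX_i\to\cW$, $\sI:\cW\to\cX_i$ and $w:\cX_2\to\cX_1$, and $wT=T^{-1}w$.

For $y=h^{*-1}1\in Y(F)$ put $W_g(y)=\rho_i(h)W(gh)$. With $dh=dy$, a change of variables gives
\begin{align}
\sI W(gn(x))&=\int_{|Ny|=1}W_g(y)\psi(\la x,y\ra)\,dy,\label{eq:I}\\
\int_J\vartheta(gn(x))\psi(-\la x,y\ra)\,dx&=|Ny|^{-d}\,(\sF T^m\vartheta)_g(y),\qquad m=\val Ny.\label{eq:F}
\end{align}
With the Iwasawa decomposition, these formulas show that the operators preserve the support conditions. They also show that $\sF T^m\sI=\delta_{m,0}$, and that $\vartheta$ is determined by the functions $\sF T^m\vartheta$.

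Let $\vartheta_0\in\cX_i^K$ be supported on $KH^1$, with value $1$ or $\varphi_0$ at the identity. Put $W_0=\sF\vartheta_0$, and let $\gamma_m$ be the composite
\[
\cW\xrightarrow{\ \sI\ }\cX_2\xrightarrow{\ T^mw\ }\cX_1\xrightarrow{\ \sF\ }\cW.
\]
By \eqref{eq:F}, the function $(\sF T^m\vartheta_0)_1$ equals $q^{-md}\vartheta_0(1)$ on $\{y\in J(\cO):\val Ny=m\}$, and it vanishes elsewhere. In particular $W_0$ does not depend on $i$.

\begin{Lem}\label{lem:gen}
There are non-commutative polynomials $\mathsf p_m$ such that, for $\vartheta_0\in\cX_1$ and all $m\in\zz$,
\[
\sF T^m\vartheta_0=\mathsf p_m(\gamma_\bullet)W_0.
\]
The same polynomials work for $E_7$, and for $\PGL_6$ with either $\rho$.
\end{Lem}

\begin{proof}
Consider $\PGL_6$ first. Let $a_m$ be the Hecke operator defined by $q^{-3m}$ times the characteristic function of $\{g\in M_6(\cO):\val\det g=m\}$. Put $a_m^\vee(g)=a_m(g^{-1})$. We claim that $\sF T^m\vartheta_0$ equals $a_m*W_0$ if $i=1$, and $a_m^\vee*W_0$ if $i=2$.

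Indeed, the value of $a_m*W_0$ at $\diag(1,y)$ is the integral of
\[
a_m\begin{pmatrix}\alpha&\beta\\0&y\alpha\end{pmatrix}\psi(-\tr\alpha^{-1}\beta)\,\rho(\alpha)\vartheta_0(1)
\]
over the Shalika subgroup. The matrix $\alpha$ is integral, and the integral over $\beta$ forces $\alpha^{-1}$ to be integral. This gives the claim for $i=1$. For $i=2$, evaluate in the same way at $\diag(y^{-1},1)$.

By Tamagawa's identity, $\sum a_m\zeta^m=\mathcal E(\zeta)^{-1}$, where $\mathcal E(\zeta)$ has Satake transform $\prod_{l=1}^6(1-q^{-1/2}z_l\zeta)$. It follows that $\sI W_0=\mathcal E^\vee(T^{-1})\vartheta_0$ in $\cX_2$, since both sides have the same image under every $\sF T^m$. Hence $w\sI W_0=\mathcal E^\vee(T)\vartheta_0$. So $\gamma_m$ acts on $W_0$ as the coefficient of $\zeta^m$ in
\[
\frac{\mathcal E^\vee(\zeta^{-1})}{\mathcal E(\zeta)}=q^{-3}\zeta^{-6}\exp\sum_{r\ge1}\frac{q^{-r/2}-q^{r/2}}r\Big(\sum_lz_l^r\Big)\zeta^r.
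\]
These coefficients generate the Hecke algebra, and the $\gamma_m$ commute with it. This gives the polynomials $\mathsf p_m$.

For $E_7$, extend $\Lambda$ to a map from $\cX$ to the space $\cX$ of $\PGL_6$ with trivial coefficients, by integrating over $U$-orbits in the $\zz$-cover $G(F)/H^1$ of $X(F)$. This map commutes with $T$ and $w$. It sends $\vartheta_0$ to $\vartheta_0$ by \eqref{eq:lang}.

It also commutes with $\sI\sF$. By \eqref{eq:I} and \eqref{eq:F}, that operator acts on each function $x\mapsto\vartheta(gn(x))$ as the Fourier multiplier $\mathbf 1_{|Ny|=1}$. Let $U_\infty$ be the stabilizer of $\infty$ in $U$. For $l\in L(F)$ and $x'\in J'$, the value $\Lambda\vartheta(ln(x'))$ is a character of $l$ times
\[
\int_{U/U_\infty}\Lambda_J\big[x\mapsto\vartheta(lun(x))\big](x')\,du.
\]
The integrand has compact support in $u$, because $|\nu|$ of the Iwasawa component of $lu$ is bounded above and below there. The map $\Lambda_J$ commutes with the Fourier transform and with multiplication by functions of $N$. This gives the assertion.

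Since $\sI$ is injective, it remains to show that $\Lambda$ is injective on $\cX^K$. By the Iwasawa decomposition and Gaussian elimination, every $K$-orbit in $X(F)$ contains a point
\[
x_e=\big(\infty,\diag(\varpi^{-e_1},\varpi^{-e_2},\varpi^{-e_3})\big)\in X',\qquad e_1\ge e_2\ge e_3\ge0.
\]
Let $c\in H$ be a scalar such that $c$ and $c-1$ are units, over an unramified extension if necessary. Consider the map $gH\mapsto gcg^{-1}$. The image of $x_e$ lies in $L$ and has Cartan coordinate $\sum e_i\beta_i^\vee$, which determines $e$. For $l\in L$ and $u\in U$, the Cartan coordinate of $lu$ dominates that of $l$. So $Ux_e$ meets $Kx_{e'}$ only if $e'\ge e$ in the resulting partial order.

The module $\cX^K$ is free over $\mathbb C[T^{\pm1}]$ on the characteristic functions of lifts of the orbits. In this basis $\Lambda$ is triangular, and its diagonal entries are nonzero by positivity. Hence it is injective.
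\end{proof}

\subsection{Matching}
Fix $f\in\cS(X)^K$. On $\PGL_6$, the letter $f$ will stand for $\Lambda f$, and we now take $\rho=\sigma$. In the coordinates $(u,u+z)\in J\times J$, the invariant measure on $X$ is $|Nz|^{-2d}du\,dz$. The function $1/Nz$ extends to a regular function on $X$, which is nonzero exactly on this coordinate patch. So the part of the support of $f$ where $\val Nz$ is bounded is compact.

A generic point of $G(F)/H^1\times X(F)$ has the form
\begin{equation}\label{eq:normal}
g\cdot\big(\eta^{-j},(-x,1-x)\big),
\end{equation}
with $j\in\zz$ unique and $x\in J$ unique up to $R(F)$. We have $\pi(-x,1-x)=\car x$, since $t=x$ on $X'$. For $\vartheta\in\cX_i^K$, let $\mu_j(\vartheta)$ be the image under $\car x$ of the measure $\vartheta\otimes f$ on the set of points with given $j$. On $\PGL_6$, the value of $\vartheta$ at \eqref{eq:normal} is understood to be $\wt_{T^{-j}\vartheta(g)}(x)$.

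By the Iwasawa decomposition we may take $g=n(u)h_zn(x)$. With suitably normalized measures, $\mu_j(\vartheta)$ is then the image under $\mu_J$, or $\mu'_J$, of the Schwartz function
\[
\Phi_j(x)=\int T^{-j}\vartheta\big(n(u)h_zn(x)\big)\,f(u,u+z)\,|Nz|^{-d}\,du\,dz.
\]
For $W\in\cW^K$, let $\kappa(W)$ be the measure on $\{P(0)\ne0\}$ attached in the same way to
\[
\Psi_W(\xi)=|N\xi|^{-d}\int W_{n(u)h_z}(\xi)\,f(u,u+z)\,|Nz|^{-d}\,du\,dz.
\]
This is a Schwartz function on each set $\val N\xi=m$. The measure $\kappa(W)$ does not depend on $i$. Indeed, the two versions of $W_g(\xi)$ differ by $\sigma(\xi)$, and $\wt_{\xi\varphi}(\xi)=\wt_\varphi(\xi)$.

Let $c$ be the quotient of the volumes of $Y(\cO)\subset J$ and $\GL_3(\cO)\subset J'$. We mark objects on $\PGL_6$ by a prime. We say that $\vartheta$ and $\vartheta'$ \emph{match} if $\mu_j(\vartheta)=c\,\mu_j(\vartheta')$ for all $j$. We say that $W$ and $W'$ match if $\kappa(W)=c\,\kappa(W')$.

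\begin{Lem}\label{lem:ops}
If $W$ matches $W'$, then $\gamma_mW$ matches $\gamma_mW'$. Moreover, $\vartheta$ matches $\vartheta'$ if and only if $\sF T^m\vartheta$ matches $\sF T^m\vartheta'$ for all $m$.
\end{Lem}

\begin{proof}
By \eqref{eq:F}, the Fourier transform of $\Phi_j$ agrees with $\Psi_{\sF T^{m-j}\vartheta}$ on the set $\val N\xi=m$. The second assertion therefore follows from Proposition~\ref{prop:fourier}. It shows that $T$ and $\sF$ preserve matching. So does $\sI$, because $\sF T^m\sI=\delta_{m,0}$.

It remains to consider $w$. We have $w^{-1}(-x,1-x)=(x^{-1},(x-1)^{-1})$, and the difference of these two points is $z=(x(x-1))^{-1}$. Hence right translation by $w$ changes the data of \eqref{eq:normal} to
\[
gwh_z,\qquad 1-x,\qquad -j-\val\big(Nx\cdot N(1-x)\big).
\]
On $\PGL_6$ we may take $h_z=\diag(z,1)$, on which $\rho_2$ is trivial. As $|\Delta(1-x,v)|=|\Delta(x,v)|$, the weight is unchanged. Thus $w$ acts on the family $(\mu_j)$ by the same transformation of $\zz\times\fc(F)$ for both groups.
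\end{proof}

\begin{Lem}\label{lem:seed}
The functions $W_0$ and $W_0'$ match.
\end{Lem}

\begin{proof}
Substituting $\xi=h_z^*y$, we see that $\kappa(W_0)$ is the image of
\[
\mathbf 1_{Y(\cO)}(y)\,\psi(\la u,y\ra)\,f(u,u+z)\,|Nz|^{-d}\,dy\,du\,dz.
\]
The group $H(\cO)$ fixes $f$ and is transitive on $Y(\cO)$, so we may set $y=1$. Then $\kappa(W_0)=\operatorname{vol}(Y(\cO))\,\mu_J(\Theta)$, where
\[
\Theta(z)=|Nz|^{-d}\int_Jf(u,u+z)\psi(\tr u)\,du.
\]
The same holds on $\PGL_6$ with $\Theta'\otimes\varphi_0$. The function $\Theta$ is $R(\cO)$-invariant, and it is a Schwartz function on each set $\val Nz=m$. By row 2, it suffices to prove $\Lambda_J\Theta=\Theta'$.

For $u',z'\in J'$ we have
\begin{equation}\label{eq:Lam}
\Lambda f(u',u'+z')=|Nz'|^{-6}\int_{J^+\times J^+}f(u'+u_1,\,u'+z'+u_2)\,du_1\,du_2.
\end{equation}
Indeed, the global trivialization of $\det T^+X$ differs from the coordinate one by a unit on the patch, hence by a constant times a power of $Nz'$. The scalars of $H$ lie in the derived group of $L$, and invariance under them gives the exponent $-18/3$. The constant is fixed by \eqref{eq:hecke}.

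Fix $z'$ and put $\Psi(u)=\int_{J^+}f(u,u+z'+u_2)\,du_2$. This function is invariant under $J(\cO)$ and $U_H(\cO)$. So $\hat\Psi$ is supported on $J(\cO)$ and invariant under $U_H(\cO)^*=U_H(\cO)$. By \eqref{eq:lang} for $Y$, this group is transitive on $1+J^+(\cO)$. Therefore
\[
|Nz'|^{9}\Lambda_J\Theta(z')=\hat\Psi(1)=\int_{1+J^+}\hat\Psi=\int_{J'\oplus J^+}\Psi(u)\psi(\tr u)\,du.
\]
By \eqref{eq:Lam}, the right side is $|Nz'|^{6+3}\Theta'(z')$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(2) for $E_7$}
By Lemmas \ref{lem:gen}--\ref{lem:seed}, $\sF T^m\vartheta_0$ matches $\sF T^m\vartheta_0'$ for all $m$, where $\vartheta'_0\in\cX_1$. By Lemma~\ref{lem:ops}, $\vartheta_0$ matches $\vartheta'_0$. Since $f$ is $K$-invariant,
\[
\sum_j\mu_j(\vartheta_0)=\mu(f),\qquad\sum_j\mu_j(\vartheta'_0)=\mu'(\Lambda f\otimes\varphi_0).
\]
These two measures are thus proportional, with a constant independent of $f$. The constant is $1$ when $\varphi_0$ is normalized as in the introduction. \qed

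\section{Examples and applications}\label{s:app}

\subsection{Zeta functions of orders}
Yun \cite{Yu} expresses the orbital integrals of the unit function on $\mathfrak{gl}_n$ through the zeta function of an order. The values of this zeta function at $2$ and $4$ are orbital integrals as well.

\begin{Cor}
Let $J$ be the Jordan algebra of row 1 or row 2. Let $P\in\cO[\tau]$ be monic and separable of degree $n$, and put $\mathcal R=\cO[\tau]/P$. The density at $P$ of the characteristic polynomial of a Haar-random element of $J(\cO)$ is
\[
c\sum_{I}[\mathcal R:I]^{-k},
\]
where $I$ runs over the ideals of finite index in $\mathcal R$, and $c$ does not depend on $P$.
\end{Cor}

\begin{proof}
By Section~\ref{s:cases}, the distribution is proportional to the image of $|\Delta|^{k-1}dt\,dv$ on $M_n(\cO)\times\cO^n$. The set $\{\Delta\ne0\}$ is $\GL_n\times\fc$, with $\Delta=\det g$ and $|\Delta|^{-1}dt\,dv=dg\,dP$. The density is therefore proportional to $\sum[M:\mathcal R]^{-k}$, where $M=g^{-1}\cO^n$ runs over the $\mathcal R$-stable lattices in $F[\tau]/P$ that contain $\mathcal R$. As $\mathcal R$ is Gorenstein, duality turns this into the sum over ideals.
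\end{proof}

\subsection{Endoscopic varieties}
In rows 3 and 5 with $r>0$, the variety $X_1$ of Section~\ref{ss:nontube} is among the endoscopic varieties of $X$ listed in \cite{Le1}. That section proves smooth transfer from $X$ to $X_1$, and the fundamental lemma for all spherical functions, provided that the orbital integrals on $X_1$ are twisted by $|N|^{a-1}$.

No transfer factor can replace this twist. Consider a separable polynomial with $P(1)=0$ and $P(0)\neq0$. The transversal slices of $X$ and $X_1$ are split quadratic spaces of dimensions $2a$ and $2$. So the germs of orbital integrals on $X$ are spanned by $1$ and $|P(1)|^{a-1}$, and the untwisted germs on $X_1$ are spanned by $1$ and $\val P(1)$. The function $|P(1)|^{a-1}$ is not a quotient of two germs of the second kind. A stabilization that includes such varieties must therefore allow non-unitary characters on the endoscopic side.

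\end{document}
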